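# Deformations of parahoric shtukas: formal completions of integral local Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every formal completion of an integral local Shimura variety at a closed point is isomorphic to the corresponding completion of the local model. There is no restriction on the prime, the reductive group, the parahoric or the Frobenius element. This proves a conjecture of Gleason and Pappas–Rapoport for all minuscule cocharacters.

## 1. Introduction

Let $(G,b,\mu)$ be a local Shimura datum over $\mathbb Q_p$ with reflex field $E$, and let $\mathcal G$ be a parahoric $\mathbb Z_p$-model of $G$. Put $k=\overline{\mathbb F}_p$ and $O=O_{\breve E}$. Let $\mathcal M$ be the integral local Shimura variety [SW, Def. 25.1.1], and let $M$ be the local model over $O$. Our sign conventions are those of [PR1].

A point $x\in\mathcal M(k)$ is a coset $h\mathcal G(\breve{\mathbb Z}_p)$ such that $Y_0=(h^{-1}b\phi(h))^{-1}$ defines a point $y=Y_0\mathcal G(\breve{\mathbb Z}_p)$ of $M(k)$. Gleason's formal completion $\widehat{\mathcal M}_{/x}$ is the v-sheaf of deformations of the shtuka at $x$.

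**Theorem A.** *For every $p$, every $(\mathcal G,b,\mu)$ and every $x\in\mathcal M(k)$, there is an isomorphism of v-sheaves over $\operatorname{Spd}O$*
$$\widehat{\mathcal M}_{/x}\simeq\operatorname{Spd}\widehat{\mathcal O}_{M,y}.$$

This is the minuscule case of [Gl2, Conj. 1]; see also [PR1, Conj. 3.3.5].

**Previous results.**

* Ito [It1] proved Theorem A for reductive $\mathcal G$, by constructing universal deformations of prismatic displays. Bartling [Ba] had treated the adjoint nilpotent case for $p\ge3$.
* Gardner–Madapusi [GM] extended Ito's deformation theory over $\mathbb Z_p$ to all $p$-adic bases. They assume a 1-bounded cocharacter of the integral model, and they list the parahoric case as an open problem.
* Pappas–Rapoport [PR2] proved Theorem A, and representability of $\mathcal M$, for data of abelian type when $p\neq2$, and for certain groups of types A and C when $p=2$. See [ShW] for further representability results in abelian type.
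* Takaya [Ta, Thm. 6.21] proved representability of $\widehat{\mathcal M}_{/x}$ for parahorics contained in a hyperspecial subgroup.

**What is new.** Theorem A removes all these restrictions. It covers types $E_6$ and $E_7$, mixed type $D$ and triality, with arbitrary ramification and arbitrary parahoric level. It also covers every group at $p=2$. We do not prove global representability of $\mathcal M$, and we do not treat non-minuscule $\mu$.

**Corollary B.** *Let $\mathscr S$ be a canonical integral model of a Shimura variety at parahoric level, in the sense of [PR1, §4.2]. The completed local rings of $\mathscr S_O$ at $k$-points are isomorphic to completed local rings of the local model. In particular the special fibre is reduced.*

Indeed, these rings are by definition normal and represent sheaves $\widehat{\mathcal M}_{/x}$. Now apply Theorem A and [SW, Prop. 18.4.1].

**Method.** We construct a *gauge*: a trivialization, over the Witt vectors of $\widehat{\mathcal O}_{M,y}$, of the Frobenius twist of the universal modification, subject to a growth condition. Section 3 deduces Theorem A from a gauge by a contraction argument. Section 4 treats Weil restrictions of split groups, by deforming from equal characteristic along the equation $\hbar\tilde P(u)=p$. Section 5 descends to all adjoint groups.

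Such trivializations are used in Hodge type by Kisin–Pappas [KP]. The contraction argument descends from those of Zink and of [It1]. Splitting models are due to Pappas–Rapoport. Embeddings into Weil restrictions appear in [AGLR] and [KPZ], and comparison with equal characteristic appears in [AGLR].

## 2. Preliminaries

### 2.1. Witt vectors

For a perfectoid ring $S$ put $\mathbb A(S)=W(S^\flat)$, and let $\xi$ generate $\ker\theta$. Let $\theta_\infty:\mathbb A(S)\to W(S)$ be the map with ghost components $\theta\phi^j$. Put
$$\vartheta=\theta_\infty\circ\phi=F\circ\theta_\infty .$$
Since $\theta_\infty(\xi)=V(\text{unit})$, the element $\vartheta(\xi)$ is $p$ times a unit. So $\vartheta$ extends to $\mathbb A(S)[1/\xi]\to W(S)[1/p]$.

For a $\breve{\mathbb Z}_p$-algebra $B$, we give $W(B)$ the canonical $\breve{\mathbb Z}_p$-structure followed by $F$. This makes $\vartheta$ linear. If $B$ is reduced, $W(B)$ is $p$-torsion free.

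A *test field* is an algebraically closed, spherically complete field $C$ with value group $\mathbb R_{>0}$ and $|p|<1$. Characteristic $p$ is allowed. Then $\theta_\infty$ is surjective for $O_C$ [BMS, Lem. 3.23].

For $0\le r<1$, let $[r]$ denote the ideal of $\mathbb A(O_C)$, or of $W(O_C)$, generated by the Teichmüller lift of an element of absolute value $r$. In $W(O_C)$ it is $\{(x_j):|x_j|\le r^{p^j}\}$. The element $\xi$ is a nonzerodivisor on $\mathbb A(O_C)/[r]$.

Let $\mathcal K(r)\subset\mathcal G(\mathbb A(O_C))$ and $\mathcal W(r)\subset\mathcal G(W(O_C))$ be the kernels of reduction modulo $[r]$. Étale coordinates at the identity give
$$\theta_\infty\mathcal K(r)=\mathcal W(r),\qquad \vartheta\mathcal K(r)=\mathcal W(r^p).\tag{2.1}$$

### 2.2. Quoted results

**(LM)** [AGLR, Thms. 1.2 and 6.16], [GL]. The scheme $M$ is flat, projective and normal, with reduced special fibre. It is functorial in $(\mathcal G,\mu)$. Its v-sheaf is the closure of the flag variety of type $\mu$ in $\mathrm{Gr}_{\mathcal G}$, and $L^+\mathcal G$ acts on it through an algebraic action of $\mathcal G$. The special fibre is the $\mu$-admissible locus. These results also hold for parahorics over $\breve{\mathbb Z}_p$.

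**(Gl)** [Gl2, Thm. 3 and its proof], [PR2, §3.4]. For $\operatorname{Spa}(R,R^+)$ over $\operatorname{Spd}O$, define:

* $\mathcal K$, the group of $h\in\mathcal G(W(R^+))$ with $h\equiv1$ modulo $[\varpi]$ for some pseudo-uniformizer $\varpi$;
* $\mathcal L$, the set of $Y\in\mathcal G(W(R^+)[1/\xi])$ whose class lies in $M^\diamond$, with $Y\equiv Y_0$ modulo some $[\varpi]$.

Then $\mathcal L$ is a $\mathcal K$-torsor over $\operatorname{Spd}\widehat{\mathcal O}_{M,y}$ for the action $Y\mapsto Yh$. It is a $\mathcal K$-torsor over $\widehat{\mathcal M}_{/x}$ for the action $Y\mapsto\phi(h)^{-1}Yh$.

**(Ad)** [PR2, Prop. 5.3.1], [SW, Prop. 21.5.1]. Both $\widehat{\mathcal M}_{/x}$ and $M$ are obtained by base change from the corresponding objects for $G_{\rm ad}$.

**(dJ)** [dJ, Thm. 7.4.1]. A normal, flat, complete Noetherian local $\breve{\mathbb Z}_p$-algebra with residue field $k$ is the ring of functions bounded by $1$ on its rigid generic fibre.

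### 2.3. Lifts and gauges

In this subsection $\mathcal G$ may be any parahoric over $\breve{\mathbb Z}_p$. Let $A$ be the completed local ring at $y$ of $M$, or of its base change to the integers of a finite extension of $\breve E$. It is normal by (LM).

Let $A^+$ be an absolute integral closure of $A$, let $S$ be its $p$-adic completion, and put $\Gamma=\operatorname{Aut}(A^+/A)$. The ring $S$ is perfectoid and $p$-torsion free. The rings $S$, $\mathbb A(S)$ and $W(S)$ are henselian local with residue field $k$.

A *point* of $A$ or of $S$ is a local homomorphism $a$ to $O_C$, where $C$ is a test field. Put $\rho(a)=\max|a(\mathfrak m_A)|<1$. Every point of $A$ extends to $S$, uniquely up to $\Gamma$.

We say that $Y\in\mathcal G(\mathbb A(O_C)[1/\xi])$ *represents* $a\in M(O_C)$ if its class in $\mathrm{Gr}_{\mathcal G}(C)$ is $a$. In that case $hY$ represents $\theta(h)a$ for $h\in\mathcal G(\mathbb A(O_C))$, and the reduction of $Y$ to the residue field gives the specialization of $a$.

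For a point $a$ and $\rho(a)\le r<1$, an *$r$-lift* of $a$ is a representative $Y$ with $Y\equiv Y_0$ in $\mathcal G((\mathbb A(O_C)/[r])[1/\xi])$. We have $\mathbb A(O_C)[1/\xi]\cap B_{\rm dR}^+=\mathbb A(O_C)$, and $\xi$ is regular modulo $[r]$. Hence
$$Y,Y'\text{ are $r$-lifts of }a\ \Longrightarrow\ Y^{-1}Y'\in\mathcal K(r).\tag{2.2}$$

**Lemma 2.1.** (a) *If $f\in S[1/p]$ satisfies $|a(f)|\le1$ at all points of characteristic $0$, then $f\in S$.* (b) *$S^\Gamma=A$.*

*Proof.* (a) By approximation we may assume $f\in A^+[1/p]$. At a point of $A$, the roots of its minimal polynomial are the values of $f$ at the extensions of that point. So the coefficients are bounded by $1$. By (dJ) they lie in $A$.

(b) The generic fibre of $\operatorname{Spf}A$ has a v-cover by affinoid perfectoids on which the map from $A$ extends to $S$. The two pullbacks of $f\in S^\Gamma$ to a fibre product agree at every geometric point. So $f$ descends to a function bounded by $1$ on this smooth rigid space. By (dJ) the function is an element of $A$, and by (a) that element equals $f$. ∎

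**Lemma 2.2.** *There are $Y_S\in\mathcal G(\mathbb A(S)[1/\xi])$ and $0<\epsilon\le1$ with the following properties. Under any map $S\to O_C$, local or not, $Y_S$ represents the induced element of $M(O_C)$. For each point $a$ of $S$, the element $a(Y_S)$ is a $\rho(a)^\epsilon$-lift of $a$.*

*Proof.* Let $S'=\prod C_i^+$ be a product of points covering $\operatorname{Spa}(S[1/p],S)$. Since $S$ is $p$-torsion free, $S\to S'$ is a $p$-complete arc-cover.

By the extension theorems of Kedlaya and Anschütz (see [Gl2, §2]), the map $\operatorname{Spa}(S'[1/p],S')\to\mathrm{Gr}_{\mathcal G}$ comes from some $Y'\in\mathcal G(\mathbb A(S')[1/\xi])$. Formalizations of maps to $\mathrm{Gr}_{\mathcal G}$ are unique [Gl1, §4], [AGLR, §4]. So $Y'$ represents the correct point under every map $S'\to O_C$.

The perfectoid ring $S''=S'\widehat\otimes_SS'$ embeds in a product of rings $O_C$. The ratio of the two pullbacks of $Y'$ has no pole on any factor, so it lies in $\mathcal G(\mathbb A(S''))$. Arc-descent for finite projective modules over $\mathbb A(-)$ [It2] gives a $\mathcal G$-torsor over $\mathbb A(S)$, trivialized away from $\xi$. Here exactness of the descended tensor functor is checked at the closed point. The torsor is trivial, and this gives $Y_S$ with the first property.

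Let $\mathfrak n\subset\mathbb A(S)$ be generated by the $[f]$ with $f\in\mathfrak m_{S^\flat}$. Then $\mathbb A(S)/(\mathfrak n,p^n)=W_n(k)$ for all $n$. The element $Y_S^{-1}Y_0\in\mathcal G((\mathbb A(S)/\mathfrak n)[1/p])$ has integral image in $G(\breve{\mathbb Q}_p)$. Therefore its coordinates lie in the image of $\mathbb A(S)$.

Since $\mathcal G$ is smooth and $\mathbb A(S)$ is henselian, this element lifts to $\mathcal G(\mathbb A(S))$. After changing $Y_S$ we thus have $Y_S\equiv Y_0$ modulo finitely many $[f_i]$. A power of each $f_i^\sharp$ lies in $\mathfrak m_AS$, and this gives $\epsilon$. ∎

**Definition 2.3.** A *gauge* over $A$ is an element $g\in\mathcal G(W(A)[1/p])$ with the following property, for some $0<\epsilon\le1$: every point $a$ has a $\rho(a)^\epsilon$-lift $Y$ with
$$g(a)=\vartheta(Y).$$
Given a representation $\mathcal G\to\mathrm{GL}_N$, a *linear gauge* is a matrix $g\in\mathrm M_N(W(A)[1/p])$ satisfying instead
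$$g(a)\in\vartheta(Y)\bigl(1+\mathrm M_N([\rho(a)^\epsilon])\bigr).$$

We may always decrease $\epsilon$. By (2.2), the second condition does not depend on the lift $Y$. For a linear gauge, Lemma 2.1(a) applied to Witt components gives
$$c:=\vartheta(Y_S)^{-1}g\in\mathrm{GL}_N(W(S)).\tag{2.3}$$
The inverse of $g$ is $\Gamma$-invariant, so $g\in\mathrm{GL}_N(W(A)[1/p])$ by Lemma 2.1(b).

## 3. A gauge gives the theorem

**Proposition 3.1.** *Suppose that $A=\widehat{\mathcal O}_{M,y}$ has a gauge, and that the stabilizer of $y$ in $\mathcal G_k$ is smooth. Then $\widehat{\mathcal M}_{/x}\simeq\operatorname{Spd}A$.*

### 3.1. Adapting the gauge to the orbit

Choose $\beta\in\mathcal G(\breve{\mathbb Z}_p[[s_1,\dots,s_d]])$ with $\beta(0)=1$, such that $s\mapsto\beta(s)y$ identifies $\operatorname{Spf}k[[s]]$ with the completion of the orbit of $y$. This is possible because the stabilizer is smooth. Lift each $s_i$ to $\sigma_i\in\mathfrak m_A$.

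By the implicit function theorem, the equations $\sigma(\beta(s)^{-1}a)=0$ have a unique solution $s=s(a)$, given by elements of $\mathfrak m_A$. Put $a^\perp=\beta(s(a))^{-1}a$. The endomorphism $a\mapsto a^\perp$ of $\operatorname{Spf}A$ sends the completed orbit to the closed point.

If $f_0\in\mathcal G(O_C)$ reduces to $1$, then $f_0a$ lies in the completed orbit modulo elements of size at most $\rho(a)$. Hence
$$\rho((f_0a)^\perp)\le\rho(a).$$

Replace the given gauge $g_{\rm old}$ by
$$g(a)=\beta([s(a)]^p)\,g_{\rm old}(a^\perp).$$
It has the following stronger property.

> (∗) If $\rho(a)^\epsilon\le r<1$ and $f_0\equiv1$ modulo elements of size at most $r$, then $g(f_0a)=\vartheta(Y')$ for an $r$-lift $Y'$ of $f_0a$.

To see this, write $g_{\rm old}((f_0a)^\perp)=\vartheta(Y'')$ with $Y''$ an $r$-lift of $(f_0a)^\perp$. Since $|s(f_0a)|\le r$, we can take $Y'=\beta([s(f_0a)^\flat])Y''$.

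### 3.2. A contraction

For $f\in\mathcal G(W(O_C))$, let $f_0\in\mathcal G(O_C)$ be its image.

**Lemma 3.2.** *Let $Y$ be an $r$-lift of $a$, where $0<r<1$ and $\rho(a)^\epsilon\le r$. The formula*
$$\Phi(f)=g(f_0a)^{-1}F(f)\,\vartheta(Y)$$
*defines a map $\mathcal W(r)\to\mathcal W(r^p)$ with exactly one fixed point.*

*Proof.* Lift $f$ along $\theta_\infty$ to $\tilde f\in\mathcal K(r)$, and take $Y'$ as in (∗). Both $\tilde fY$ and $Y'$ are $r$-lifts of $f_0a$. By (2.1) and (2.2),
$$\Phi(f)=\vartheta(Y'^{-1}\tilde fY)\in\mathcal W(r^p).$$

Fix étale coordinates on $\mathcal G$ at the identity. Let $f_{ij}$ be the $j$-th Witt component of the $i$-th coordinate of $f$. Then $\mathcal W(r)=\{|f_{ij}|\le r^{p^j}\}$. It is complete for the metric
$$\operatorname{dist}(f,f')=\sup_{i,j}|f_{ij}-f'_{ij}|/r^{p^j}.$$

We claim that each $\Phi(f)_{ij}$ is a power series over $O_C$ in finitely many of these coordinates. Let $A_\infty=\bigcup_nA[[f_{ij}:j\le n]]$. For the universal $a$ and $f$, consider
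$$\kappa=g(f_0a)^{-1}F(f)g(a)\in\mathcal G(W(A_\infty)[1/p]).$$
Each Witt component of each regular function evaluated at $\kappa$ lies in some $A[[f_{ij}:j\le n]][1/p]$. By the first paragraph it is bounded by $1$ at all points of characteristic $0$. By (dJ) it is integral, so $\kappa\in\mathcal G(W(A_\infty))$.

We can therefore specialize $\kappa$ in any characteristic. Since $\Phi(f)=\kappa(f,a)\Phi(1)$, the claim follows.

A power series bounded by $\delta$ on a closed polydisc is $\delta$-Lipschitz for the sup-distance normalized by the radii. We have $|\Phi(f)_{ij}|\le r^{p^{j+1}}$. Hence
$$\operatorname{dist}(\Phi f,\Phi f')\le r^{p-1}\operatorname{dist}(f,f'),$$
and Banach's fixed point theorem applies. ∎

### 3.3. Proof of Proposition 3.1

Let $\mathcal N\subset\mathcal L$ be the subsheaf on which $\vartheta(Y)=g(a)$, where $a\in\operatorname{Spd}A$ is the class of $Y$. We show that $\mathcal N$ surjects onto both $\operatorname{Spd}A$ and $\widehat{\mathcal M}_{/x}$, with the same equivalence relation.

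We work on products of points $\prod C_i^+$, where the $C_i$ are test fields. These form a basis of the v-topology. Normalize the absolute values so that every component of the pseudo-uniformizer has size $1/2$.

Sections of $\mathcal K$ are then exactly the families $h_i\in\mathcal K(r)$ with $r<1$ independent of $i$. The rings $C_i^+$ play no role here, because they contain $\mathfrak m_{C_i}$. A section $Y$ of $\mathcal L$ gives $r$-lifts $Y_i$ of points $a_i$, with $\rho(a_i)^\epsilon\le r$, for a single $r<1$. Membership in $\mathcal N$ is checked factor by factor. So we can argue on one factor, provided all bounds depend only on $r$.

*(i) $\mathcal N\to\operatorname{Spd}A$ is surjective.* Since $g$ is a gauge, (2.2) gives $h\in\mathcal K(r)$ with $Yh\in\mathcal N$.

*(ii) $\mathcal N\to\widehat{\mathcal M}_{/x}$ is surjective.* For $h\in\mathcal K$, put $f=\vartheta(h)^{-1}$. The element $\phi(h)^{-1}Yh$ represents $f_0a$, and its image under $\vartheta$ is $F(f)\vartheta(Y)f^{-1}$. So it lies in $\mathcal N$ exactly when $\Phi(f)=f$. Lemma 3.2 and (2.1) give such an $h$ in $\mathcal K(r)$.

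*(iii) Sections of $\mathcal N$ with the same image in $\widehat{\mathcal M}_{/x}$ have the same class $a$.* Suppose $Y$ and $\phi(h)^{-1}Yh$ both lie in $\mathcal N$. Then $1$ and $f$ are both fixed by $\Phi$. Lemma 3.2, with $r$ close enough to $1$, gives $f=1$.

*(iv) The converse of (iii).* Suppose $Y$ and $Yh$ lie in $\mathcal N$, with $h\in\mathcal K(r)$. Then $\vartheta(h)=1$. In particular $\theta(\phi(h))=1$, so $\phi(h)Y$ represents $a$. Thus
$$\iota(h):=Y^{-1}\phi(h)Y\in\mathcal G(\mathbb A(O_C)).$$
This element lies in $\mathcal K(r^p)$, because $\xi$ is regular modulo $[r^p]$. It also satisfies $\vartheta(\iota(h))=1$, so we can iterate $\iota$. The limit
$$h'=\lim_n\iota^n(h)\cdots\iota(h)h\in\mathcal K(r)$$
satisfies $h'=\iota(h')h$. Equivalently, $\phi(h')^{-1}Yh'=Yh$. ∎

## 4. Weil restrictions of split groups

Let $K/\breve{\mathbb Q}_p$ be Galois of degree $e$. Let $\pi$ be a uniformizer, with minimal polynomial $\mathsf E(u)=\prod_i(u-\pi_i)$. Let $H\subset\mathrm{GL}_\ell$ be a closed split semisimple subgroup over $\mathbb Z$, whose maximal torus $T_H$ acts diagonally with weights $\omega_1,\dots,\omega_\ell$. Put
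$$\tilde{\mathcal G}=\operatorname{Res}_{O_K/\breve{\mathbb Z}_p}H\subset\mathrm{GL}_N,\qquad N=\ell e.$$

A minuscule cocharacter of this group is a tuple $(\mu_1,\dots,\mu_e)$ of minuscule cocharacters of $H$, possibly trivial. Let $\tilde M$ be its local model over $O_K$. Let $\tilde A$ be the completed local ring at a $k$-point $\tilde y=Y_0H(O_K)$.

**Proposition 4.1.**

(a) *$\tilde A$ has a linear gauge.*

(b) *If $\zeta\in\operatorname{Lie}\tilde{\mathcal G}$ reduces into the Lie algebra of the stabilizer of $\tilde y$, then $\zeta\in\operatorname{Ad}(Y_0)\operatorname{Lie}\tilde{\mathcal G}$.*

By the Cartan decomposition we may assume $Y_0=\nu(\pi)$ with $\nu\in X_*(T_H)$.

For a minuscule $\lambda$, let $U_\lambda$ be the vector group with roots $\langle\alpha,\lambda\rangle=1$. Let $Q_\lambda$ be the parabolic with roots $\langle\alpha,\lambda\rangle\le0$.

**Lemma 4.2.** *Let $d\in B$ and $d'\in B'$ be nonzerodivisors, and let $c\in B$. Let $\psi:B'\to B/dc$ be a ring map with $\psi(d')=d$. Suppose $h\in H(B)$ and $h'\in H(B')$ satisfy $h\equiv\psi(h')$ modulo $dc$.*

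*If $\lambda(d')^{-1}h'\lambda(d')\in H(B')$, then $\lambda(d)^{-1}h\lambda(d)\in H(B)$. Moreover, the two conjugates correspond under $\psi$ modulo $c$.*

*Proof.* Localize at a prime of $B$. The claim is clear if $d$ is a unit. Otherwise localize $B'$ at the inverse image of the prime.

The hypothesis puts $h'$ modulo $d'$ in $Q_\lambda$. So $h'=n(t')q'$ and $h=n(t)q$ lie in the big cell $U_\lambda Q_\lambda$. Conjugation by $\lambda(d)^{-1}$ divides $t$ by $d$. On $Q_\lambda$ it extends to a morphism $\mathbb A^1\times Q_\lambda\to Q_\lambda$.

Thus $t'=d't''$ for some $t''$, and $t\equiv d\psi(t'')$ modulo $dc$. It follows that $t/d$ is integral and congruent to $\psi(t'')$ modulo $c$. ∎

### Step 1. The convolution variety

Put $\Lambda=\mathbb Z_p[z_1,\dots,z_e]$ and $P=\prod(u-z_i)$. Let $X$ classify chains of modifications $\mathcal E_0\dashrightarrow\dots\dashrightarrow\mathcal E_e$ of $H$-torsors on the $u$-line, where $\mathcal E_0$ is trivial and the $i$-th step has type $\mu_i$ at $u=z_i$.

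The scheme $X$ is an iterated flag bundle over $\Lambda$. The torsor $\mathcal E_e$ gives a proper map from $X$ to the Beilinson–Drinfeld Grassmannian $\mathrm{Gr}_H$ over $\Lambda$.

Let $w=(\lambda_i)$ run over the tuples of Weyl conjugates of the $\mu_i$. Then $X$ is covered by the affine spaces $X_w=\prod_iU_{\lambda_i}$ over $\Lambda$, with coordinates $t_i=(t_{i\alpha})$. On $X_w$, the torsor $\mathcal E_e$ is given by
$$\gamma_w=\prod_{i=1}^e n_i(t_i)\lambda_i(u-z_i).$$

Specialize $z_i\mapsto\pi_i$. Then $X_K$ and $\tilde M_K$ are the same product of flag varieties. A point $t\in X_w(O_C)$ of characteristic $0$ is represented by
$$Y_w(t)=\prod_i n_i([t_i^\flat])\,\lambda_i(1\otimes\pi-[\pi_i^\flat]\otimes1)\in H\bigl((\mathbb A(O_C)\otimes O_K)[1/\xi]\bigr).\tag{4.1}$$
Indeed, $B_{\rm dR}^+\otimes O_K$ is a product of $e$ copies of $B_{\rm dR}^+$. In the $j$-th factor, the argument of $\lambda_i$ is a uniformizer if $i=j$, and otherwise it is a unit with residue $\pi_j-\pi_i$.

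*Claim. A classical point specializes to $\nu(\pi)$ in $\tilde M$ if and only if it specializes to $\nu(u)$ in $\mathrm{Gr}_H$.*

The two specializations are $\prod n_i([\bar t_i])\lambda_i(\pi)$ and $\prod n_i(\bar t_i)\lambda_i(u)$. Identify $O_K/\pi^e$ with $k[[u]]/u^e$. Let $U$ be the unipotent radical of a Borel subgroup containing $T_H$.

We show by induction that the $i$-th partial products lie in $U(K)\nu_i(\pi)h_i$ and $U(k((u)))\nu_i(u)h_i'$. Here $\nu_i$ is the same on both sides, and $h_i,h_i'$ are integral and congruent modulo $\pi^{e-i}$.

For the inductive step, use the Bruhat decomposition over $k$ to write $h_{i-1}n_i=v\dot wq$, and likewise on the other side. We choose the factors congruent, with $v\in U$, with $\dot w\in H(\mathbb Z)$ a Weyl representative, and with $q$ reducing into $Q_{\lambda_i}(k)$. Now apply Lemma 4.2 to $q$.

So the two specializations lie in corresponding $U$-orbits, for every $U$. In either affine Grassmannian, the orbits through $\nu$ of two opposite unipotent groups meet only in that point. This proves the claim.

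Since $\tilde M$ is flat, the claim also shows that $\nu(u)$ lies in the image of $X(k)$.

### Step 2. A graded neighbourhood

Let $\Omega\subset\mathrm{Gr}_H$ be the big cell at $\nu(u)$. It is the open locus on which the torsor, extended over $\infty$ using $\nu(u)$, is trivial on $\mathbb P^1$. Its points have unique representatives $\gamma$, with entries polynomial in $u$ and $1/P$, such that
$$\nu(u)^{-1}\gamma=1+\sum_{j\ge1}\Gamma_ju^{-j}.$$
Each bounded part of $\Omega$ is affine, with coordinates the $z_i$ and the entries of finitely many $\Gamma_j$.

Let $X^\circ\subset X$ be the preimage of $\Omega$, and put $D=\Gamma(X^\circ,\mathcal O)$. Then $D$ is a finitely generated $\Lambda$-algebra.

On each geometric fibre over $\Lambda$, the map from $X$ to its image is a resolution of a product of Schubert varieties. Their normalizations have rational resolutions [Fa], [PR0, §9]. The higher direct images of $\mathcal O$ do not depend on the resolution [CR]. Cohomology and base change now give
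$$H^i(X^\circ,\mathcal O)=0\quad(i>0).\tag{4.2}$$
They also show that $D$ is flat over $\Lambda$ and that its formation commutes with base change.

Choose a regular $\chi\in X_*(T_H)$. Choose an integer $m$ larger than all $|\langle\alpha,\chi\rangle|$ and all $|\langle\omega_a-\omega_b,\chi\rangle|$. Let $\mathbb G_m$ act by scaling $u$ and the $z_i$ with weight $m$, combined with translation by $\chi+m\nu$. The charts $X_w$ and the open set $X^\circ$ are invariant, and
$$\deg t_{i\alpha}=\langle\alpha,\chi+m(\nu-\lambda_1-\dots-\lambda_{i-1})\rangle\ne0,$$
$$\deg(\Gamma_j)_{ab}=mj+\langle\omega_a-\omega_b,\chi\rangle>0.$$
Give the $a$-th standard basis vector degree $-\langle\omega_a,\chi+m\nu\rangle$. Then the columns of $\gamma$ and of each $\gamma_w$ are homogeneous.

The scheme $X^\circ$ is proper over a positively graded affine space. So the generic point of $X^\circ\otimes\mathbb F_p$ has a limit in $X^\circ$ under $\mathbb G_m$. Let $X_{w_0}$ be a chart containing that limit.

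All coordinates of $X_{w_0}$ must have positive degree, and the limit is its origin modulo $p$. Every nonempty closed invariant subset of $X_{w_0}$ contains that point. Hence $X_{w_0}\subset X^\circ$. We obtain an inclusion of nonnegatively graded rings, each equal to $\mathbb Z_p$ in degree $0$:
$$D\subset R:=\mathcal O(X_{w_0})=\Lambda[t].$$
The origin of this chart maps to $\nu(u)$. So $\nu=\sum\lambda_i$ for $w_0=(\lambda_i)$, and therefore $|\langle\alpha,\nu\rangle|\le e$ for every root $\alpha$.

The completion of $D\otimes_\Lambda O_K$ at $(\pi,D_{>0})$ is normal. By the claim in Step 1, its generic fibre is the tube of $\tilde y$. By (dJ), this completion is $\tilde A$.

*Proof of Proposition 4.1(b).* The positive loop group acts on the closure of $X_K$ in $\mathrm{Gr}_H\otimes_\Lambda O_K$ through $\tilde{\mathcal G}_{O_K}$. The map from $\operatorname{Spf}\tilde A$ to this closure is equivariant for the formal group. Both assertions follow from the generic fibre by flatness.

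So the reduction of $\zeta$ in $\operatorname{Lie}H\otimes k[u]/u^e$ fixes $\nu(u)$. When $\langle\alpha,\nu\rangle>0$, its $\alpha$-component is therefore divisible by $u^{\langle\alpha,\nu\rangle}$. Since $\langle\alpha,\nu\rangle\le e$, the $\alpha$-component of $\zeta$ is divisible by $\pi^{\langle\alpha,\nu\rangle}$. ∎

Put $\hat R=O_K[[t]]$. Give it the monomial valuation $v$ with $v(\pi)=m$ and $v(t_{i\alpha})=\deg t_{i\alpha}$.

Choose homogeneous elements $b_j\in D$ lifting a basis of $D\otimes_\Lambda k\subset k[t]$. Every element of $\tilde A$ is uniquely a series $\sum c_jb_j$ with $c_j\in O_K$. The initial forms of the $b_j$ in $\operatorname{gr}_v\hat R=k[\pi,t]$ are independent over $k[\pi]$, because they are independent modulo $\pi$. Thus
$$v\Bigl(\sum c_jb_j\Bigr)=\min_j\,(v(c_j)+\deg b_j).$$

Let $d_0\ge m$ bound the degrees of a set of generators of $D$. We conclude that
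$$\tilde A[1/p]\cap\hat R=\tilde A,\qquad |a(f)|\le\rho(a)^{v(f)/d_0}\tag{4.3}$$
for all $f\in\tilde A$ and all points $a$ of $\tilde A$.

### Step 3. Deformation from equal characteristic

For a $\mathbb Z$-graded $p$-torsion free ring $B$, define the graded ring
$$\mathbb W(B)=\bigoplus_{n\in\mathbb Z}\mathbb W(B)_n,\qquad\mathbb W(B)_n=\{(x_j)\in W(B):x_j\in B_{np^j}\}.$$
The rule $f\mapsto[f]^p$ on homogeneous elements defines a ring map $\psi:B\to\mathbb W(B)/p$. It multiplies degrees by $p$. Additivity holds because $[f]+[f']-[f+f']=V(x)$ with $x\in\mathbb W(B)_{pn}$ for $f,f'\in B_n$, and because $FV=p$.

For a graded $\Lambda$-algebra $B$ of this kind, put
$$d_i=u-[z_i]^p,\qquad\tilde P=\prod d_i,\qquad\mathscr B(B)=\mathbb W(B)[u,\hbar]/(\hbar\tilde P-p).$$
Here $\deg u=pm$ and $\deg\hbar=-pme$.

Both $\tilde P$ and $\hbar$ are nonzerodivisors in $\mathscr B(B)$, since $p$ is a nonzerodivisor in $\mathbb W(B)[u,\hbar]$ modulo either of them. We have $\mathscr B(B)/\hbar=(\mathbb W(B)/p)[u]$. Extend $\psi$ to $B[u]\to\mathscr B(B)/p$ by $u\mapsto u$, and define
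$$\tilde\gamma_w=\prod_i n_i([t_i]^p)\lambda_i(d_i).$$

Cover $X^\circ$ by the invariant affine opens $X_w\cap X^\circ$. Let $B$ be the ring of an intersection of these opens which lies in both $X_w$ and $X_{w'}$. We claim that
$$\tilde\gamma_w^{-1}\tilde\gamma_{w'}\in H(\mathscr B(B)).\tag{4.4}$$

Let $\tau_i\in H(B[u])$ be the transition function for $\mathcal E_i$. Let $\tilde\tau_i$ be the corresponding ratio of partial products of $\tilde\gamma_w$ and $\tilde\gamma_{w'}$. Then
$$\tilde\tau_i=\lambda_i(d_i)^{-1}\,n_i([t_i]^p)^{-1}\tilde\tau_{i-1}\,n_i'([t_i']^p)\,\lambda_i'(d_i).$$
Here $\lambda_i'$ is conjugate to $\lambda_i$ under $H(\mathbb Z)$. Since $p=\hbar d_1\cdots d_e$, Lemma 4.2 shows inductively that $\tilde\tau_i$ is integral and that
$$\tilde\tau_i\equiv\psi(\tau_i)\pmod{\hbar d_{i+1}\cdots d_e}.$$
This proves (4.4).

Consequently the graded free modules $\mathscr V(B)=\tilde\gamma_w\mathscr B(B)^\ell$ do not depend on $w$, and they form a Čech system on our cover. Modulo $\hbar$, this system has a global homogeneous basis, given by the columns of $\psi(\gamma)$.

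By (4.2), the augmented Čech complex $0\to D\to\check C^\bullet(\mathcal O)$ is exact in each degree. Filtering by powers of $V$ shows that
$$0\to\mathbb W(D)\to\check C^\bullet(\mathbb W)$$
is exact. Its terms are $p$-torsion free, so it stays exact modulo $p$. Therefore
$$\check H^1(\mathscr V/\hbar)=0,\qquad\check H^0(\mathscr B/\hbar^n)=\mathscr B(D)/\hbar^n.$$

So the columns of $\psi(\gamma)$ lift compatibly to homogeneous global sections of $\mathscr V/\hbar^n$ for all $n$. Fix $q$ with $\tilde P^q\mathscr V\subset\mathscr B^\ell$. We obtain compatible matrices with homogeneous entries,
$$g_n\in\mathrm M_\ell(\mathscr B(D)/\hbar^n),\qquad h_n\in\mathrm M_\ell(\mathscr B(R)/\hbar^n),\qquad g_n=\tilde P^q\tilde\gamma_{w_0}h_n.\tag{4.5}$$
Here $h_1=\psi(\gamma_{w_0}^{-1}\gamma)$ has determinant $1$.

### Step 4. Specialization to mixed characteristic

With our convention, $W(O_K)\otimes O_K=W(O_K)[u]/\mathsf E^\phi(u)$. The polynomials $\prod(u-[\pi_i])$ and $\mathsf E(u)$ agree modulo $VW(O_K)$. Applying $F$ shows that $p$ divides $\tilde P$ in $W(O_K)\otimes O_K$. The quotient is a unit, as one sees in $W(k)\otimes O_K$.

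The assignments $z_i\mapsto\pi_i$, $u\mapsto1\otimes\pi$ and $\hbar\mapsto p/\tilde P$ therefore define compatible maps
$$\mathscr B(D)\to W(\tilde A)\otimes O_K,\qquad\mathscr B(R)\to W(\hat R)\otimes O_K.$$

Although $\hbar$ becomes a unit, the matrices (4.5) converge. Indeed, an element of fixed degree divisible by $\hbar^n$ is a sum of terms $\hbar^iu^lf$, with $f$ a homogeneous Witt vector and
$$pml+\deg f\ge pmen-\text{const}.$$
These terms tend to zero for the product of the adic topologies on the Witt components. Call the limits $g_\infty$ and $h$.

The element $\det h_n$ has degree $0$ and is congruent to $1$ modulo $\hbar$. So $\det h_n-1$ is $\hbar$ times an element of positive degree, and it maps into the maximal ideal. Hence $h$ is invertible.

Let $J\subset W(\hat R)$ be the closed ideal $\{(x_j):v(x_j)\ge p^j\}$. Homogeneous Witt vectors of positive degree map into $J$. Those of degree $0$ do not involve $t$. Therefore $h\equiv h|_{t=0}$ modulo $J\otimes O_K$. Put
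$$g=\tilde P^{-q}g_\infty\,(h|_{t=0})^{-1}\in\mathrm M_N(W(\tilde A)[1/p]).$$
Over $\hat R$ we then have
$$g\in\tilde\gamma_{w_0}\bigl(1+\mathrm M_N(J)\bigr).\tag{4.6}$$

### Step 5. From one chart to all points

Take $S$, $Y_S$ and $\epsilon$ for $\tilde A$ as in Lemma 2.2. Put $c=\vartheta(Y_S)^{-1}g$. Let $f\in S[1/p]$ be the $j$-th Witt component of an entry of $c-1$.

Consider a characteristic $0$ point $a$ of $S$ whose restriction to $\tilde A$ comes from a point $t$ of $\hat R$. By (4.1), it is represented by $Y_{w_0}(t)$, and $\vartheta(Y_{w_0}(t))=\tilde\gamma_{w_0}(t)$. By (4.6), $|a(f)|\le1$.

Suppose moreover that $t$ lies in the polydisc
$$\Delta=\{|t_{i\alpha}|\le|\pi|^{\deg t_{i\alpha}/m}\}.$$
Then $a(Y_S)$ and $Y_{w_0}(t)$ are both $|\pi|^{\epsilon/m}$-lifts. By (2.2) and (4.6), $|a(f)|\le|\pi|^{\epsilon p^j/m}$.

Choose $f'\in\tilde A^+[1/p]$ with $f-f'\in p^{p^j}S$. It satisfies the same two bounds. Let $T^n+\sum c_iT^{n-i}$ be its minimal polynomial over $\tilde A[1/p]$.

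The first bound and (4.3) give $c_i\in\tilde A$, so $f\in S$. The sup-norm on $\Delta$ is $|\pi|^{v/m}$, so the second bound gives $v(c_i)\ge i\epsilon p^j$. By (4.3), at *every* point $a$ of $S$,
$$|a(f')|\le\max_i|a(c_i)|^{1/i}\le\rho(a)^{\epsilon p^j/d_0}.$$
The same bound holds for $f$, since $|p|\le\rho(a)$.

Thus $a(c)\equiv1$ modulo $[\rho(a)^{\epsilon/d_0}]$, and $g$ is a linear gauge. This proves Proposition 4.1(a). ∎

## 5. Adjoint groups

Assume now that $G$ is adjoint. Put $\mathfrak g=\operatorname{Lie}\mathcal G_{\breve{\mathbb Z}_p}$ and $A=\widehat{\mathcal O}_{M,y}$.

**Lemma 5.1.** *There are $K$ and $H$ as in Section 4, and an isomorphism $G_K\simeq H_K$, such that $G_{\breve{\mathbb Q}_p}\subset\operatorname{Res}_{K/\breve{\mathbb Q}_p}H$ extends to a homomorphism $\mathcal G_{\breve{\mathbb Z}_p}\to\tilde{\mathcal G}$ with*
$$\mathfrak g=\mathfrak g[1/p]\cap\operatorname{Lie}\tilde{\mathcal G}.$$

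*Proof.* The group $G$ is quasi-split over $\breve{\mathbb Q}_p$. Choose an apartment containing the facet of $\mathcal G$, with maximal torus $T$. Choose a Chevalley–Steinberg system, and a rational point $\mathbf x$ of the facet. Write $\omega$ for the valuation.

We use the description of $\mathcal G$ in [BT, §§4.1–4.6]. The torus $T$ is induced, since $G$ is adjoint. So its contribution to $\mathfrak g$ is a product of rings of integers. For a relative root $a$ that is neither divisible nor multipliable, the integral root group is $\{r\in L_a:\omega(r)\ge-a(\mathbf x)\}$.

For a multipliable root $a$, the integral root group is
$$\{(r,s)\in L_a^2:s+\bar s=r\bar r,\ \omega(s)\ge-2a(\mathbf x)\}.$$
Let $-2\delta_a\le0$ be the largest valuation of an element of trace $1$ for $L_a/L_{2a}$. Every element of this root group satisfies $\omega(r)\ge-a(\mathbf x)+\delta_a$. By [BT, §4.3], the Lie algebra of its smooth model is
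$$\{r:\omega(r)\ge-a(\mathbf x)+\delta_a\}\oplus\{s:s+\bar s=0,\ \omega(s)\ge-2a(\mathbf x)\}.\tag{5.1}$$

Multipliable roots come from absolute factors of type $A_{2n}$, and $\delta_a$ is constant on each such factor. Write the roots of the factor as $\varepsilon_i-\varepsilon_j$ with $-n\le i,j\le n$. The roots lying over multipliable roots are those involving $\varepsilon_0$.

Define $\mathbf x'\in X_*(T)_{\mathbb Q}$ by adding $\delta_a\varepsilon_0^\vee$ to $\mathbf x$ on each of these factors. On the two roots carrying the coordinates $r$ and $\bar r$, this changes the value by $+\delta_a$ and $-\delta_a$. The values of all other roots are unchanged.

Take a Galois splitting field $K$ with $\mathbf x'\in X_*(T)\otimes\omega(K^\times)$. Let $H_{O_K}$ be the hyperspecial model at $\mathbf x'$. The inequalities above show that $H(O_K)$ contains the integral torus and the integral root groups. These generate $\mathcal G(\breve{\mathbb Z}_p)$, so the homomorphism extends by [BT, 1.7.6].

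The equality of Lie algebras holds on each weight space. For a multipliable root, the stronger of the two conditions imposed on $r$ by $\mathbf x'$ is exactly the one in (5.1). ∎

Fix this embedding and the resulting representation $\mathcal G_{\breve{\mathbb Z}_p}\to\mathrm{GL}_N$. Then $\mathfrak g$ is a direct summand of $\mathfrak{gl}_N$. By (LM) there is an equivariant map $M_{O_K}\to\tilde M$. Pulling back the linear gauge of Proposition 4.1 gives a linear gauge over $A'=A\otimes_OO_K$.

**Lemma 5.2.** *The stabilizer in $\mathcal G_k$ of any $y\in M(k)$ is smooth.*

*Proof.* By Proposition 4.1(b) and Lemma 5.1, the Lie algebra of the stabilizer lies in the image of $\mathfrak g\cap\operatorname{Ad}(Y_0)\mathfrak g$.

This intersection is the Lie algebra of the smooth connected Bruhat–Tits group of $\{\mathbf x,Y_0\mathbf x\}$. One sees this root by root in an apartment containing both points. The special fibre of that group is reduced and fixes $y$, so it maps into the reduced stabilizer.

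Hence the stabilizer and its reduction have the same Lie algebra, and the stabilizer is smooth. ∎

**Lemma 5.3.** *$A$ has a linear gauge.*

*Proof.* Put $A^{(i)}=A\otimes_OO_K^{\otimes i}$, with all tensor products over $O$. Let $g$ be a linear gauge over $A'=A^{(1)}$. Consider the cocycle
$$h=(p_1^*g)^{-1}p_2^*g\in\mathrm{GL}_N(W(A^{(2)})[1/p]).$$

*The cocycle is integral.* The ring $A$ is normal and $A^{(2)}$ is finite free over it. So it suffices to check integrality after base change to the strict henselization $\mathcal V$ of $A_\eta$, for each prime $\eta$ minimal over $p$. Since $M_k$ is reduced, $\mathcal V'=\mathcal V\otimes_OO_K$ is a discrete valuation ring.

Let $\lambda$ be an $\breve E$-rational cocharacter of $T$ in the class $\mu$. It defines a section of $M$ over $O$. This section is represented by
$$Y_\lambda=\operatorname{Nm}\lambda(1\otimes\pi_E-[\pi_E^\flat]\otimes1),$$
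where $\pi_E$ is a uniformizer of $O$ and the norm is taken from $O$ to $\breve{\mathbb Z}_p$. The element
$$g_\lambda=\vartheta(Y_\lambda)=\operatorname{Nm}\lambda(1\otimes\pi_E-[\pi_E]^p\otimes1)$$
is defined over $W(O)[1/p]$.

By (LM), the orbits of the reductions of these sections are open in $M_k$, and their union is dense. By Lemma 5.2 and the fibral criterion, the orbit maps $\mathcal G_O\to M$ of these sections are smooth.

The prime $\eta$ maps to a generic point of $M_k$. So the tautological point of $M(\mathcal V)$ equals $f_0\lambda$ for some such $\lambda$ and some $f_0\in\mathcal G(\mathcal V)$. Lift $f_0$ to $f\in\mathcal G(W(\mathcal V))$, and put $g_\eta=F(f)g_\lambda$.

Embed $\mathcal V'$ in some $O_C$ by a local map, and extend $A'\to O_C$ to $S$. Since $\theta_\infty$ is surjective, $g_\eta$ is the image under $\vartheta$ of a representative of the tautological point. By Lemma 2.2 and (2.3),
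$$g_\eta^{-1}g\in\mathrm{GL}_N(W(O_C))\cap\mathrm{GL}_N(W(\mathcal V')[1/p])=\mathrm{GL}_N(W(\mathcal V')).$$
As $g_\eta$ is defined over $\mathcal V$, it cancels in $h$. So $h$ is integral.

*The cocycle satisfies a growth condition.* By (2.2), $a(h)\equiv1$ modulo $[\rho(a)^\epsilon]$ at every point $a$ of $A^{(2)}$. Let $\mathfrak m$ be the maximal ideal of $A^{(2)}$. By the valuative criterion, the $j$-th Witt components of $h-1$ lie in $\mathfrak m$ and in the integral closure of $\mathfrak m^{\lfloor\epsilon p^j\rfloor}$.

The ring $A^{(2)}$ is complete and reduced. By Rees's theorem [HS, Thm. 9.1.2], there is $n_0$ with $\overline{\mathfrak m^{n+n_0}}\subset\mathfrak m^n$ for all $n$. After decreasing $\epsilon$, the $j$-th components therefore lie in $\mathfrak m^{\lceil\epsilon p^j\rceil}$.

*The cocycle is a coboundary with growth.* Let $e'=[K:\breve E]$. The $A$-module $A^{(i)}$ has basis $\pi^{n_1}\otimes\dots\otimes\pi^{n_i}$ with $0\le n_l<e'$. Give $\alpha\cdot\pi^{n_1}\otimes\dots\otimes\pi^{n_i}$ the order $e'\operatorname{ord}_{\mathfrak m_A}(\alpha)+\sum n_l$. This defines a multiplicative filtration with
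$$\mathfrak m^s\subset\mathrm{Fil}^s\subset\mathfrak m^{\lceil s/e'\rceil}.$$
The retraction $O_K\to O$ given by the coefficient of $1$ yields a filtered contracting homotopy of the Amitsur complex. So that complex is exact on every graded piece.

Put $J^{(i)}=\{(x_j)\in W(A^{(i)}):x_j\in\mathrm{Fil}^{\lceil\epsilon p^j\rceil}\}$. Filter the groups $1+\mathrm M_N(J^{(i)})$ first by powers of $V$, and then filter each subquotient by $\mathrm{Fil}$. Both filtrations are complete. The resulting graded pieces are the additive groups $\mathrm M_N(\operatorname{gr}^sA^{(i)})$.

Successive approximation now gives $c'\in1+\mathrm M_N(J^{(1)})$ with $h=p_1^*c'\,(p_2^*c')^{-1}$. Then $gc'$ descends to $W(A)[1/p]$, and it is a linear gauge. ∎

**Lemma 5.4.** *$A$ has a gauge.*

*Proof.* Let $g$ be a linear gauge over $A$, and let $c$ be as in (2.3). Write $\mathfrak{gl}_N=\mathfrak g\oplus\mathfrak q$. The map
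$$\mathcal G\times\mathfrak q\to\mathrm M_N,\qquad(c_1,\zeta)\mapsto c_1(1+\zeta)$$
is étale at $(1,0)$. Since $W(S)$ is henselian, there is a unique factorization $c=c_1(1+\zeta)$ with $(c_1,\zeta)$ reducing to $(1,0)$.

For $\tau\in\Gamma$, the elements $\tau(Y_S)$ and $Y_S$ represent the same points. So $\tau(Y_S)=Y_Sh_\tau$, where $h_\tau\in\mathcal G(\mathbb A(S))$ reduces to $1$. Thus $\tau(c)=\vartheta(h_\tau)^{-1}c$. Uniqueness gives $\tau(\zeta)=\zeta$, and so $\zeta$ is defined over $W(A)$ by Lemma 2.1(b).

The representation is a closed immersion on generic fibres. Therefore
$$g(1+\zeta)^{-1}=\vartheta(Y_S)c_1$$
lies in $\mathcal G(W(A)[1/p])$.

Let $a$ be a point, and put $r=\rho(a)^\epsilon$. We have $a(c)\equiv1$ modulo $[r]$. Uniqueness of étale lifts over $W(O_C)/[r]$ gives $a(c_1)\in\mathcal W(r)$. By (2.1), $a(c_1)=\vartheta(h)$ for some $h\in\mathcal K(r^{1/p})$. Then $a(Y_S)h$ is the $\rho(a)^{\epsilon/p}$-lift required in Definition 2.3. ∎

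**Proof of Theorem A.** By (Ad) we may assume that $G$ is adjoint. Lemmas 5.2 and 5.4 then give the two hypotheses of Proposition 3.1. ∎
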